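\documentclass[reqno]{amsart}
\usepackage{amssymb,esint}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\K}{\mathbb K}
\newcommand{\Lf}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\title{Inelastic collisions for the cubic wave equation in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of the focusing energy-critical wave equation on $\R^{1+4}$ that converge, as $t\to+\infty$, to a sum of solitons with distinct velocities. If two of the solitons have a Coulomb tail, as ground states do, we prove that the solution radiates as $t\to-\infty$. The number of solitons, their signs and their velocities are arbitrary. No non-cancellation condition and no rate of convergence are assumed.
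\end{abstract}

\maketitle

\section{Introduction}

We study collisions of solitons for the equation
\begin{equation}\label{nlw}
\Box u=u^3,\qquad (t,x)\in\R\times\R^4,\qquad \Box=\p_t^2-\Delta .
\end{equation}
Solutions are real, continuous in the energy space $\dot H^1\times L^2$, and in $L^3L^6$ locally in time; see \cite{KM}. We write $\p=(\p_t,\nabla)$. Each nonzero solution $Q\in\dot H^1$ of $-\Delta Q=Q^3$ generates solitons $Q_\ell(x-\ell t)$, $|\ell|<1$, where
\[
Q_\ell(x)=Q\big(x+(\gamma-1)|\ell|^{-2}(\ell\cdot x)\ell\big),\qquad \gamma=(1-|\ell|^2)^{-1/2}.
\]
Any such $Q$ is smooth and $O(\la x\ra^{-2})$, see \cite{DKM16}. Its \emph{charge} is
\[
\frac1{4\pi^2}\int Q^3=\lim_{|x|\to\infty}|x|^2Q(x).
\]
The ground states $\pm W$, with $W=(1+|x|^2/8)^{-1}$, have charge $\pm8$.

A solution on $[0,\infty)$ is a \emph{pure multi-soliton} with profiles $Q^1,\dots,Q^J$ and distinct velocities $\ell_1,\dots,\ell_J$ if
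\begin{equation}\label{ms}
\Big\|\p u(t)-\sum_j\frac1{\lambda_j(t)^2}\big(-\ell_j\cdot\nabla Q^j_{\ell_j},\nabla Q^j_{\ell_j}\big)\Big(\frac{\cdot-x_j(t)}{\lambda_j(t)}\Big)\Big\|_{2}\to0
\end{equation}
as $t\to+\infty$, with
\begin{equation}\label{par}
\lambda_j(t)+\lambda_j(t)^{-1}+|x_j(t)-\ell_jt|\le t^{o(1)}.
\end{equation}
Thus constant parameters and logarithmic corrections are both allowed. The solution need not exist for all negative times. However, for large $R$ the small data theory extends it to $\{|x|>R+|t|\}$, where it scatters backward in time. We can therefore define
\[
\cE(R):=\lim_{t\to-\infty}\|\p u(t)\|_{L^2(|x|>R+|t|)}.
\]
The collision is \emph{elastic} if $u$ is also a sum of solitons as $t\to-\infty$, in which case $\cE$ vanishes identically.

For radial solutions, the absence of elastic collisions is the central step in the proof of soliton resolution \cite{DKM13,DKMM,JL}. Without symmetry, the resolution holds along a sequence of times \cite{DJKM}. As far as we know, inelasticity for solitons with different velocities has been proved for the energy-critical wave equation only in five dimensions. There Martel and Merle \cite{MM18,MM25} construct multi-solitons made of ground states, and show that they radiate in the past provided an explicit sum over the parameters is nonzero. In \cite{MM26} they reach all such solutions with collinear velocities that converge at a rate $t^{-1/2-\delta}$. Their proof relies on an exterior energy inequality for radial free waves in odd dimensions. The basic inequality of this type is false in even dimensions \cite{CKS}. In addition, the interactions in \eqref{nlw} are of size $t^{-2}$, and we know of no construction or classification of ground state multi-solitons from which to start. Our main result needs none.

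\begin{thm}\label{th1}
Let $u$ be a pure multi-soliton, and suppose that at least two of its profiles have nonzero charge. Then
\[
\limsup_{R\to\infty}R^3\,\cE(R)>0.
\]
In particular, for any $J\ge2$, any signs and any distinct velocities, no collision of $J$ ground states satisfying \eqref{ms}, \eqref{par} is elastic.
\end{thm}

The profiles may be excited states, degenerate or not. Two limitations should be pointed out. The theorem does not apply to the multi-solitons of Yuan \cite{Y}, whose profiles have charge zero. It also does not decide the conjecture, stated in \cite{Y} following \cite{MM16}, that ground state multi-solitons with constant parameters do not exist even in one time direction.

Theorem~\ref{th1} comes from a rigidity statement in which no profiles appear. Let
\[
r_j(t,x)=|x-\ell_jt|_{\ell_j},\qquad |y|_\ell^2=|y|^2+\gamma^2(\ell\cdot y)^2,
\]
so that $r_j$ is the distance to the line $x=\ell_jt$ in its rest frame. We write $X=(t,x)$ and $\Omega_R=\{t+|x|>R\}$.

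\begin{thm}\label{th2}
Let $u$ be a solution on $[0,\infty)$, bounded in the energy space, and let $\ell_1,\dots,\ell_J$ be distinct. Suppose that for some nondecreasing function $d$ with $1\le d(t)\le t^{o(1)}$,
\begin{equation}\label{H}
\int_{\min_j|x-\ell_jt|\ge d(t)}(|\p u|^2+u^4)\,dx\to0,\qquad \|u\|_{L^3L^6([t,t+1])}\le t^{o(1)}
\end{equation}
as $t\to+\infty$. If $\cE(R)=o(R^{-3})$, then as $T\to\infty$
\[
T^2u(TX)\to\varphi(X):=\sum_j c_j\,r_j(X)^{-2}
\]
in $L^3_{\rm loc}$ on $\Omega_0$ minus the lines $x=\ell_jt$, and at most one of the constants $c_j$ is nonzero.
\end{thm}

The radiation is detected by integrals over null hyperplanes. For $\omega\in\Sp^3$ let $k=(1,\omega)$, $\la k,X\ra=t-\omega\cdot x$, $\nu_j=1-\ell_j\cdot\omega$, and
\[
\cR f(s,\omega)=\int_{\R^4}f(s+\omega\cdot x,x)\,dx .
\]
Fix a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $\delta>0$ let $\chi_j=\chi(r_j/\delta t)$ if $t>0$, and $\chi_j=0$ otherwise. On $\Omega_0$ put
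\begin{equation}\label{defI}
G=\Big(1-\sum_j\chi_j\Big)\varphi^3,\qquad I(\omega)=\cR G(1,\omega).
\end{equation}
The function $I$ is the pattern of the radiation produced by the overlap of the Coulomb fields. Without radiation it has to be cancelled by the multipoles of the solitons. We show that these can only produce polynomials in $\omega$, $\nu_j^{-1}$ and $\log\nu_j$. The cancellation is then excluded as follows.

\begin{prop}\label{prop:alg}
If at least two of the real numbers $c_j$ are nonzero, then $I$ is not a polynomial in $\omega$, $\nu_j^{-1}$, $\log\nu_j$, $1\le j\le J$.
\end{prop}

The proof reduces to velocities on one line, where a discrete Hilbert form and a Hankel form appear. The same two kernels describe the exterior energy of radial free waves in even dimensions \cite{CKS}. As in that paper, the decisive sign comes from writing the Hankel operator as the square of the Laplace transform. We combine it with an identity of Montgomery and Vaughan \cite{MV}.

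In Section~\ref{decay} we show that the absence of radiation forces a rate of decay. This uses a virial identity, as in \cite{KM,JL}, and an orthogonality argument related to the double Duhamel trick of \cite{CKSTT}. In Section~\ref{asym} we compute the radiation by means of the Mellin transform, a tool used for linear waves in \cite{BVW}, and deduce both theorems. Proposition~\ref{prop:alg} is proved in Section~\ref{alg}, which is independent of the others.

\section{Decay of the kinetic energy}\label{decay}

In this section $u$ satisfies the hypotheses of Theorem~\ref{th2}. We set
\[
D_j=\p_t+\ell_j\cdot\nabla,\qquad \Gamma_j(\delta)=\{t>0,\ r_j\le\delta t\},\qquad \Gamma(\delta)=\bigcup_j\Gamma_j(\delta).
\]
We take $\delta$ so small that the convex cones $\Gamma_j(6\delta)$ are disjoint and lie in $\{|x|<t\}$. The cutoff $b=1-\sum_j\chi(2r_j/\delta t)$, with $b=1$ for $t\le0$, vanishes on $\Gamma(\delta/2)$ and equals $1$ off $\Gamma(\delta)$. We split the source as
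\[
F_j=(1-\chi(t))\chi_ju^3\quad(1\le j\le J),\qquad F=\sum_{j\ge1}F_j,\qquad F_0=u^3-F .
\]
Solutions and sources are rescaled by $u_T(X)=Tu(TX)$ and $F^T(X)=T^3F(TX)$. A \emph{window} is a fixed compact subinterval of $(0,\infty)$ for the rescaled time.

Let $E$ be the advanced fundamental solution of $\Box$. It is a multiple of $(t^2-|x|^2)^{-3/2}$ inside the backward cone. Sobolev norms of functions of $(s,\omega)$ are taken in $s$, with values in $L^2(\Sp^3)$. For $g\in C_c^\infty((R,\infty)\times\Sp^3)$ let
\[
\Psi_g(X)=\int_{\Sp^3}\p_sg(\la k,X\ra,\omega)\,d\omega,\qquad \psi_g=\p_t\Psi_g .
\]
Then $\Psi_g$ is a free wave supported in $\Omega_R$, and $\|\p\Psi_g(t)\|_2=c\|g\|_{\dot H^{1/2}}$ by Plancherel's theorem. Moreover $\int f\psi_g=\la\p_s^2\cR f,g\ra$.

\begin{prop}\label{prop:decay}
For every small $\delta>0$,
\begin{gather}
\|\p(bu)\|_{L^\infty L^2(\Omega_T)}+\|bu\|_{L^\infty L^4(\Omega_T)}+\|bu\|_{L^3L^6(\Omega_T)}\le T^{-1+o(1)},\label{out}\\
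\big\||D_ju_T|+r_j|\p u_T|+|u_T|\big\|_{L^2(\Gamma_j(2\delta)\cap\{1\le t\le2\})}\le T^{-1+o(1)}.\label{in}
\end{gather}
For large $R$ we have $u=E*F+E*F_0$ in $\Omega_R$, and for $g$ as above
\begin{equation}\label{rad}
\Big|\la\p_s^2\cR F,g\ra+\int F_0\psi_g\Big|\les\cE(R)\|g\|_{\dot H^{1/2}}.
\end{equation}
\end{prop}

We use the small data theory in two forms. On the domain of dependence of a set where its data are small, $u$ agrees with a small global solution. Covering a compact set $K$ by small double cones and choosing good time slices, we deduce that $\|u\|_{L^3L^6(K)}\les\|u\|_{H^1(K')}$ for any neighborhood $K'$ of $K$, provided the right-hand side is small.

\subsection{Linear estimates}

\begin{lem}\label{lem:lin}
Let $K\subset\{|x|<t\}$ be compact.

\emph{(a)} If $v$ is a free wave, then
\[
\sum_m\|(v+E*f)_{2^m}\|_{H^1(K)}^2\les\|\p v(0)\|_2^2+\|f\|_{L^1L^2}^2 .
\]
If $f$ is supported in $\Gamma(\delta)$, then
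\[
\|E*f\|^2_{L^3L^6}+\|\p E*f\|^2_{L^\infty L^2}\les\sum_m\|f\|^2_{L^1L^2(2^m\le t\le2^{m+1})}.
\]

\emph{(b)} Suppose that $K$ is disjoint from $\Gamma_j(2\delta)$. Let $\theta\in C_c^\infty(0,\infty)$ equal $1$ near all values of $\la k,X\ra$ with $X\in K$. For $f$ supported in $\Gamma_j(2\delta)$ and in a fixed window,
\[
\|E*f\|_{H^1(K)}\les\|\theta\,\p_s\cR f\|_{H^{1/2}}+\|f\|_{L^1}.
\]
\end{lem}

\begin{proof}
(a) Fix $\alpha<1$. Let $A(t)$ be either $\mathbf 1_{|x|\le\alpha t}e^{\ii t|\nabla|}$ or $t^{-1}\mathbf 1_{|x|\le\alpha t}|\nabla|^{-1}e^{\ii t|\nabla|}$. Well inside the light cone, the kernels of $e^{\ii t|\nabla|}$ and $|\nabla|^{-2}e^{\ii t|\nabla|}$ are $O(t^{-4})$ and $O(t^{-2})$. Together with Hardy's inequality, this gives $\|A(t)A(t')^*\|_{2\to2}\les t'/t$ for $0<t'\le t$. By Schur's test,
\[
\sum_m\sup_{2^m\le t\le2^{m+1}}\|A(t)h\|_2^2\les\|h\|_2^2 .
\]
The first claim follows by Minkowski's inequality. The second follows from the dual bound, the Strichartz estimates, and the Christ--Kiselev lemma \cite{CK} applied to the sum over $m$.

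(b) For $a\in C^\infty(\Sp^3)$ let
\[
E_a(X)=c\int_{\Sp^3}\int_\R a(\omega)e^{\ii\tau\la k,X\ra}\tau|\tau|\,d\tau\,d\omega,
\]
with $c$ chosen so that $E_1=E$ for $t<0$. The distribution $E_a$ is smooth off the lines $\R k$, $\omega\in\operatorname{supp}a$.

Fix $X_0\in K$. By convexity, the closed sets of $\omega$ for which the ray $X_0+\R_+k$, respectively $X_0-\R_+k$, meets $\overline{\Gamma_j(2\delta)}$ are disjoint. Take $a=1$ near the first set and $a=0$ near the second. Then $(E-E_a)(X-Y)$ is smooth for $X$ near $X_0$ and $Y$ in the support of $f$. Now $E_a*f$ is a multiple of
\[
\int a(\omega)\big(|\p_s|\p_s\cR f\big)(\la k,X\ra,\omega)\,d\omega .
\]
Replacing $\p_s\cR f$ by $\theta\p_s\cR f$ causes an error $O(\|f\|_{L^1})$ in $C^1(K)$. What remains is a free wave whose energy norm is $\les\|\theta\p_s\cR f\|_{H^{1/2}}$.
\end{proof}

\subsection{Estimates near the solitons}

\begin{lem}\label{lem:hardy}
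Let $1\le\sigma<2$, $y_0\in\R^4$, and $r=|x-\ell_jt-y_0|_{\ell_j}$. Let $\xi\in C_c^\infty(\{r>0\})$, and suppose that $\|u\|_{L^\infty L^4(\operatorname{supp}\xi)}$ is sufficiently small. Then
\[
\int r^\sigma\xi^2\big(|\p u|^2+r^{-2}u^2\big)\les\int r^\sigma\Big[\big(\xi^2+r^2|\p\xi|^2\big)|D_ju|^2+|\nabla\xi|^2u^2\Big].
\]
\end{lem}

\begin{proof}
Drop the index $j$. Put $q(\eta)=|\eta|^2-(\ell\cdot\eta)^2$ and $\phi=r^{\sigma/2}\xi$. The equation reads $D^2u-2\ell\cdot\nabla Du-q(\nabla)u=u^3$. Multiplying by $\phi^2u$ gives
\[
\int q(\nabla(\phi u))=\int u^2q(\nabla\phi)+\int\phi^2u^4+\int Du\,(D-2\ell\cdot\nabla)(\phi^2u).
\]
By Hardy's inequality, the left-hand side is at least $\int r^{-2}\phi^2u^2$. Since $q(\nabla r)=1$ and $\sigma^2/4<\sigma/2<1$, we have $q(\nabla\phi)\le\frac\sigma2r^{-2}\phi^2+Cr^\sigma|\nabla\xi|^2$. The quartic term is absorbed by the Sobolev inequality. The last term is at most
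\[
\varepsilon\int\big(|\nabla(\phi u)|^2+r^{-2}\phi^2u^2\big)+C_\varepsilon\int(\phi^2+r^2|\p\phi|^2)|Du|^2 .
\]
Take $\varepsilon$ small, and recall that $\p_t=D-\ell\cdot\nabla$.
\end{proof}

Fix $\sigma\in(1,2)$. For $T=2^m$ define, with all norms taken over $1\le t\le2$,
\[
e_m=\|u_T\|^2_{H^1(\Gamma(6\delta)\setminus\Gamma(3\delta))},\qquad k_m=\sum_j\|D_ju_T\|^2_{L^2(\Gamma_j(6\delta))},\qquad a_m=e_m+k_m .
\]
By \eqref{H}, $e_m\to0$ and $k_m$ is bounded. Let $\rho=C_0d(T^2)/T\le T^{-1+o(1)}$, with $C_0$ large, and put
\[
\bar a_m=T^{-\sigma+o(1)}+\sum_{l\ge-m_0}2^{-l/2}a_{m+l}.
\]
The constant $m_0$ may increase from line to line.

Apply Lemma~\ref{lem:hardy} to $u_T$, with a cutoff to $\rho\le r_j\le6\delta t$, and use Hardy's inequality on $r_j\le2\rho$. On every window this gives
\begin{equation}\label{hardy}
\int_{\Gamma_j(5\delta)}r_j^\sigma\big(|\p u_T|^2+r_j^{-2}u_T^2\big)\le C\delta^\sigma{\sum}'k_l+C_\delta{\sum}'e_l+C\rho^\sigma .
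\end{equation}
Here ${\sum}'$ runs over the dyadic scales that meet a slightly larger window, and $C$ does not depend on $\delta$. The same bound holds with $\sigma=1$. On $r_j\ge\rho$ we use
\[
\|u_T\|_3^3\le\|u_T\|_4\|r_j^{1/2}u_T\|_4\|r_j^{-1/2}u_T\|_2,
\]
and on $r_j\le\rho$ we use H\"older's inequality. It follows that on every window
\begin{equation}\label{L1}
\|F_j^T\|_{L^1}\les o(1){\sum}'a_l+\rho\les o(1)\,\bar a_m^{1/2}.
\end{equation}

Next, let $(t',x')$ be the rest frame of the $j$th line. Thus $|x'|=r_j$, and $\p_{t'}$ is a multiple of $D_j$. Multiply the equation for $u_T$ by $\zeta(t')\tilde\chi\cdot(x'\cdot\nabla_{x'}u_T+u_T)$. Here $\zeta$ is a time cutoff, and $\tilde\chi$ equals $1$ on $\Gamma_j(3\delta)$ and $0$ off $\Gamma_j(4\delta)$. The terms in $|\nabla_{x'}u_T|^2$ and $u_T^4$ cancel except where $\p\tilde\chi\ne0$, so that
\[
\int\zeta\tilde\chi\,(\p_{t'}u_T)^2\le\Big|\int\zeta'\tilde\chi\,\p_{t'}u_T\,(x'\cdot\nabla_{x'}u_T+u_T)\Big|+C_\delta{\sum}'e_l .
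\]
We have $r_j^2\les\delta^{2-\sigma}r_j^\sigma$ on the support. Hence \eqref{hardy} and the Cauchy--Schwarz inequality give
\begin{equation}\label{virial}
k_m\le C\delta\sum_{|l|\le3}k_{m+l}+C_\delta\sum_{|l|\le3}e_{m+l}+T^{-\sigma+o(1)}.
\end{equation}
We choose $\delta=\delta(\sigma)$ small enough for the absorptions below. In particular, $a_m\to0$.

The next lemma shows that waves emitted by different solitons do not cancel each other.

\begin{lem}\label{lem:sep}
Let $\theta,\tilde\theta\in C_c^\infty(0,\infty)$, with $\tilde\theta=1$ near the support of $\theta$. Then
\[
\sum_j\|\theta\,\p_s\cR F_j^T\|^2_{H^{1/2}}\les\|\tilde\theta\,\p_s^2\cR F^T\|^2_{H^{-1/2}}+o(1)\,\bar a_m .
\]
\end{lem}

\begin{proof}
Only the part of $F^T$ in a window matters, and all integrals below are restricted to it. We first claim that, uniformly over the half-cones $\mathcal C=\{t=t_0\pm|x-x_0|\}$,
\begin{equation}\label{flux}
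\int_{\mathcal C\cap\Gamma_j(2\delta)}u_T^4\,dx\le T^{o(1)},\qquad \int_{\mathcal C\cap\Gamma_j(2\delta)\cap\{r_j\ge\rho\}}u_T^4\,dx=o(1).
\end{equation}
The energy flux identity and the Sobolev inequality give
\[
\|v\|_{L^4(\mathcal C)}\les\|\p v(t_*)\|_2+\|\Box v\|_{L^1L^2}
\]
on any time interval containing $t_*$. The half-cone meets the line $x=\ell_jt$ at one point, at time $t_Y$ say. No point of $\mathcal C$ is timelike separated from this point.

Put $d'=d(T^2)/T$. If $C_0$ is large, every point of $\mathcal C$ with $r_j\ge\rho$ satisfies $|x-\ell_jt_*|\ge|t-t_*|+2d'$ for one of the three times
\[
t_*=t_Y,\qquad t_*=t_Y\pm2d'/(1-|\ell_j|).
\]
Points of $\mathcal C\cap\Gamma_j(2\delta)$ satisfy $|t-t_Y|\les\delta t$, so they are not influenced by the data at time $t_*$ near the other lines. The first part of \eqref{H} and the small data theory give the second bound in \eqref{flux}. Points of $\mathcal C$ with $r_j\le\rho$ satisfy $|t-t_Y|\les\rho$. They contribute at most $T^{o(1)}$, by the second part of \eqref{H}.

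Let $P_n$, $n\ge1$ dyadic, be Littlewood--Paley projections in $s$. Put $\eta=(2-\sigma)/8$, $\beta_j=\chi(r_j/\rho)$, and
\[
w_{j,n}=3\big(\chi_j-\mathbf 1_{n\le T^\eta}\beta_j\big)D_ju_T+u_TD_j\chi_j,\qquad g_{j,n}=P_n\big[\theta\nu_j^{-1}\cR(u_T^2w_{j,n})\big].
\]
By \eqref{hardy}, $\|w_{j,n}\|_{L^2}^2\les\bar a_m$. We have $\cR D_j=\nu_j\p_s\cR$ and $D_j\beta_j=0$. Hence $P_n\theta\p_s\cR F_j^T-g_{j,n}$ vanishes for $n>T^\eta$, and otherwise equals $P_n\theta\p_s\cR(\beta_ju_T^3)$. The latter is $O(n^{3/2}\rho)$ in $L^2$. The total contribution of these errors to the squared $H^{1/2}$ norm is $O(T^{4\eta}\rho^2)=o(T^{-\sigma})$.

Let $i\ne j$. Then $\la g_{i,n},g_{j,n}\ra$ is the integral of $(u_T^2w_{i,n})(X)\,(u_T^2w_{j,n})(X')$ against a kernel
\[
\iint p(\tau/n)\,e^{\ii\tau(t-t'-\omega\cdot(x-x'))}A(\omega,X,X')\,d\omega\,d\tau,
\]
with $p$ a bump function, $A$ smooth, and $|X-X'|\gtrsim1$. If $|x-x'|\ll|t-t'|$, we integrate by parts in $\tau$. Otherwise we first apply stationary phase on $\Sp^3$. In both cases the kernel is bounded by
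\[
Cn^{-1/2}\big\la n(|t-t'|-|x-x'|)\big\ra^{-2}.
\]
Apply the Cauchy--Schwarz inequality to the two factors $w_{i,n}(X)u_T^2(X')$ and $w_{j,n}(X')u_T^2(X)$, and use \eqref{flux}. This gives
\[
|\la g_{i,n},g_{j,n}\ra|\les n^{-3/2}\Phi_n\,\bar a_m,
\]
where $\Phi_n=o(1)$ for $n\le T^\eta$ and $\Phi_n\le T^{o(1)}$ for $n>T^\eta$. Since $\sum_nn^{-1/2}\Phi_n=o(1)$, we obtain
\[
\sum_j\|\theta\p_s\cR F_j^T\|_{H^{1/2}}^2\les\|\theta\p_s\cR F^T\|_{H^{1/2}}^2+o(1)\bar a_m .
\]
Finally, $\|\theta\p_s\cR F^T\|_{H^{1/2}}\les\|\tilde\theta\p_s^2\cR F^T\|_{H^{-1/2}}+\|F^T\|_{L^1}$, and \eqref{L1} applies.
\end{proof}

\subsection{Summation over the scales}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Let $M\le M_1$ be large. Put
\[
R=2^{M-m_0},\qquad t_1=2^{M_1+m_0},\qquad \Omega=\Omega_R\cap\{t\le t_1\},\qquad A(M,M_1)=\sum_{m=M}^{M_1}a_m .
\]
We write $\varepsilon$ for any quantity of the form $2^{-(\sigma-o(1))M}+o_{M_1}(1)$. We write $B$ for $A(M-m_0,M_1)+\varepsilon$, with $m_0$ enlarged as needed. Assume for the moment that $B$ is small.

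We have $\Box(bu)=(bu)^3+f$, where $f=(b-b^3)u^3+[\Box,b]u$ is supported in $\Gamma(\delta)\setminus\Gamma(\delta/2)$. By \eqref{hardy}, $\|f\|^2_{L^1L^2(2^m\le t\le2^{m+1})}\les\bar a_m$. The data of $bu$ at time $t_1$ are $o_{M_1}(1)$. Solve backward from $t_1$ by contraction, using Lemma~\ref{lem:lin}(a). Since $\Omega_R$ contains the future of each of its points, $bu$ agrees on $\Omega$ with a function $\tilde u$ such that
\begin{equation}\label{str}
\|\p\tilde u\|^2_{L^\infty L^2}+\|\tilde u\|^2_{L^3L^6}\les B .
\end{equation}
In particular, $\|F_0\|^2_{L^1L^2(\Omega)}\les B^3$.

Let $g$ be supported in $R<s<ct_1$, with $c$ small. The energy scalar product of $u$ and $\Psi_g$ has time derivative $\int u^3\psi_g\,dx$. At time $t_1$, $\Psi_g$ is supported in $|x|\ge(1-c)t_1$, where the energy of $u$ is $o_{M_1}(1)$. Integrating over $t\le t_1$ gives
\begin{equation}\label{rad1}
\Big|\la\p_s^2\cR F,g\ra+\int_{t\le t_1}F_0\psi_g\Big|\les\big(\cE(R)+o_{M_1}(1)\big)\|g\|_{\dot H^{1/2}}.
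\end{equation}
If the functions $g_m$ are supported in a fixed compact subset of $\{s>0\}$, then $g=\sum g_m(2^{-m}s,\omega)$ satisfies $\|g\|^2_{\dot H^{1/2}}\les\sum\|g_m\|^2_{H^{1/2}}$. By duality and Lemma~\ref{lem:sep}, it follows that
\begin{equation}\label{sumsep}
\sum_{m=M}^{M_1}\sum_j\|\theta\p_s\cR F_j^{2^m}\|^2_{H^{1/2}}\les B^3+o_M(1)B+\varepsilon .
\end{equation}

On $\Omega$ we write
\[
u=v'+v''+E*(\mathbf 1_\Omega F_0)+\sum_jE*(\mathbf 1_{t\le t_1}F_j),
\]
where $v'$ and $v''$ are the free waves having the data of $bu$ and $(1-b)u$ at time $t_1$. We estimate the contribution of each term to $\sum_{m=M}^{M_1}e_m$.

By Lemma~\ref{lem:lin}(a), $v'$ and the term with $F_0$ contribute $O(B^3+\varepsilon)$. After rescaling by $t_1$, the data of $v''$ tend to zero in $L^1$, by \eqref{H}. They are timelike separated from the sets defining $e_m$, so $v''$ contributes $o_{M_1}(1)4^{m-M_1}$ to $e_m$.

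For $F_j^T$ we apply Lemma~\ref{lem:lin}(b) to the part in a large window. The earlier part does not contribute. The later part is timelike separated from the set defining $e_m$. Since $E$ and $\p E$ are $O(|t|^{-3})$ there, \eqref{L1} bounds its field in $C^1$ by
\[
C\sum_{l\ge0}2^{-l}\|F_j^{2^lT}\|_{L^1(1\le t\le2)}\les o(1)\bar a_m^{1/2}.
\]
Together with \eqref{sumsep}, this gives $\sum_{m=M}^{M_1}e_m\les B^3+o_M(1)B+\varepsilon$. By \eqref{virial},
\begin{equation}\label{rec}
A(M,M_1)\le C\delta\,A(M-3,M_1)+C_\delta\big(B^3+o_M(1)B\big)+\varepsilon .
\end{equation}

Since $a_m\to0$, the sums $A(M-m_0,M_1)$, $A(M,M_1)$ and $A(M,M_1+1)$ differ by $o_M(1)$. So for a small $\eta_0$ and large $M$, \eqref{rec} shows that $A(M,M_1)\le\eta_0$ implies $A(M,M_1)\le\eta_0/2$. By induction on $M_1$, the smallness assumption always holds, and $A(M):=A(M,\infty)$ is finite. Letting $M_1\to\infty$ in \eqref{rec} gives
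\[
A(M)\le C\delta A(M-3)+o(1)A(M-m_0)+2^{-(\sigma-o(1))M}.
\]
As $64C\delta\le\frac12$, induction on $M$ yields $A(M)\le2^{-(\sigma-o(1))M}$.

Now \eqref{str} and \eqref{hardy} give \eqref{out} and \eqref{in} with exponent $-\sigma/2$ in place of $-1$. This holds for every sufficiently small $\delta$, and hence also for larger $\delta$. Since $\sigma<2$ is arbitrary, both estimates follow. The remaining assertions are obtained by letting $t_1\to\infty$ in the formula for $u$ and in \eqref{rad1}.
\end{proof}

\section{Asymptotics of the radiation}\label{asym}

We keep the hypotheses of Theorem~\ref{th2} and fix $\delta$. We use \eqref{L1}, \eqref{in}, and the bound $\int r_j|u_T|^3\le\|u_T\|_4\|r_ju_T\|_4\|u_T\|_2$. They give
\begin{equation}\label{mom}
\int_{T\le t\le2T}(1+r_j)|F_j|\,dX\le T^{1+o(1)}.
\end{equation}
So for $\Re z<0$ we may define
\[
H(z,\omega)=\int F(X)\la k,X\ra^{z-1}\,dX,\qquad z(z+1)H(z,\omega)=\int s^{z+1}\p_s^2\cR F(s,\omega)\,ds .
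\]
By \eqref{out}, $\|F_0\|_{L^1L^2(\Omega_T)}\le T^{-3+o(1)}$. Decompose the last integral dyadically and apply \eqref{rad}. We find that $z(z+1)H$ extends holomorphically to $\Re z<2$, with values in $L^2(\Sp^3)$ and polynomial growth on vertical strips.

\begin{lem}\label{lem:coul}
There are real constants $c_j$, an integer $N$ and $\epsilon_0>0$ such that, on every window,
\begin{equation}\label{charge}
TF_j^T=4\pi^2\gamma_j^{-1}c_j\,\delta_0(x-\ell_jt)+O(T^{-1/2})\quad\text{in }H^{-N}.
\end{equation}
Moreover, with $P=\prod_jr_j^2$,
\begin{equation}\label{strong}
P\,(Tu_T-\varphi)=O(T^{-\epsilon_0})\quad\text{in }L^3_{\rm loc}(\Omega_0).
\end{equation}
\end{lem}

\begin{proof}
Put $m_j(t)=\int F_j(t,x)\,dx$ and $M_j(z)=\int m_j(t)t^{z-1}dt$. We have $\la k,X\ra=\nu_jt-\omega\cdot(x-\ell_jt)$. Hence, by \eqref{mom}, $H(z)-\sum_j\nu_j^{z-1}M_j(z)$ extends holomorphically to $\Re z<1$, with polynomial growth.

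For $\Re z<1$, the functions $\nu_j^{z-1}$ on $\Sp^3$ are linearly independent. Indeed, all except possibly one constant function blow up at distinct complex points of a generic great circle. Their mutual scalar products tend to zero as $|\operatorname{Im}z|\to\infty$, by the Riemann--Lebesgue lemma. So their Gram matrix is uniformly invertible for $|\Re z|\le\frac12$.

It follows that each $zM_j(z)$ extends holomorphically to this strip, with polynomial growth. Shift the contour in the Mellin inversion formula to $\Re z=\frac12$. The only possible pole is a simple one at $z=0$. Thus $m_j(T\cdot)$ is a constant plus $O(T^{-1/2})$ in some $H^{-N}_{\rm loc}(0,\infty)$. Together with \eqref{mom}, this is \eqref{charge}.

The advanced field of $4\pi^2\gamma_j^{-1}\delta_0(x-\ell_jt)$ is $r_j^{-2}$. Insert \eqref{charge} in $Tu_T=E*TF^T+E*TF_0^T$. The error coming from $t\sim2^l$, $l$ large, is $O(2^{-2l}T^{-1/2})$ in $C^0$. The term with $F_0$ is at most $T^{-2+o(1)}$ in the energy norm. Hence $Tu_T-\varphi=O(T^{-1/2})$ in $H^{-N'}_{\rm loc}(\Omega_0)$ for some $N'$.

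On the other hand, $P(Tu_T-\varphi)$ is at most $T^{o(1)}$ in $H^1_{\rm loc}(\Omega_0)$, by Proposition~\ref{prop:decay}. Interpolation and the embedding $H^{5/6}(\R^5)\subset L^3$ give \eqref{strong}.
\end{proof}

\begin{lem}\label{lem:limit}
For $g\in C_c^\infty((0,\infty)\times\Sp^3)$ we have
\[
T^3\la\p_s^2\cR F^T,g\ra\to-6\la s^{-4}I,g\ra,
\]
uniformly for $g$ in bounded sets of test functions.
\end{lem}

\begin{proof}
Since $G$ is homogeneous of degree $-6$, we have $\cR G=s^{-2}I$ for $s>0$. By \eqref{rad} and $\cE(R)=o(R^{-3})$, it suffices to prove that $\int T^3F_0^T\psi_g\to\int G\psi_g$. Note that $T^3F_0^T=(1-\sum\chi_j)(Tbu_T)^3$.

We work on a set $\Omega_c$, $c>0$, containing the support of $\psi_g$. There $Tbu_T=b\varphi+z_1+z_2$, where
\[
z_1=E*[\Box,b]y,\qquad y=Tu_T-\varphi,\qquad z_2=E*(Tbu_T^3).
\]
By \eqref{out}, $z_2$ is at most $T^{-2+o(1)}$, and $Tbu_T$ at most $T^{o(1)}$, in $L^3L^6\cap L^\infty L^4$. As $\psi_g\in L^\infty L^2$, we may drop $z_2$ from the cube.

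Next,
\[
[\Box,b]y=2\p_t(y\p_tb)-2\operatorname{div}(y\nabla b)-y\Box b .
\]
Duhamel's formula, Hardy's inequality and scaling therefore give
\[
\|z_1\|_{L^\infty L^2}\les\sum_{l\ge-m_0}\|2^lTu_{2^lT}-\varphi\|_{L^2(\{1\le t\le2\}\cap\Gamma(\delta)\setminus\Gamma(\delta/2))}\les T^{-\epsilon_0}.
\]
Also $\|z_1\|_{L^\infty L^4}\le T^{o(1)}$, so $z_1\to0$ in $L^\infty L^3$. Finally $b\varphi\in L^\infty L^3(\Omega_c)$, and stationary phase gives $\|\psi_g(t)\|_\infty\les\la t\ra^{-3/2}$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
In view of \eqref{strong} and Proposition~\ref{prop:alg}, it remains to show that $I$ is a polynomial in $\omega$, $\nu_j^{-1}$, $\log\nu_j$.

Take $\theta\in C_c^\infty(0,\infty)$ with $\int\theta(s)\,ds/s=1$. For $h\in C^\infty(\Sp^3)$ and $z<2$,
\[
z(z+1)\la H(z),h\ra=\int_0^\infty T^{z+1}\big\la\p_s^2\cR F^T,\ s^{z+1}\theta(s)h(\omega)\big\ra\,\frac{dT}T .
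\]
By Lemma~\ref{lem:limit}, $(2-z)H(z)\to-I$ in the sense of distributions as $z\uparrow2$.

In the integral of $F_j\la k,X\ra^{z-1}$, expand $\la k,X\ra^{z-1}$ to order five in $\omega\cdot(x-\ell_jt)$. Let $H_5(z)$ be the sum over $j$ of the remainders. By \eqref{strong},
\[
\int_{T\le t\le2T}(r_j/t)^6|F_j|\les T^{-1}.
\]
So $H_5$ is holomorphic for $\Re z<2$. Since the Taylor remainder carries a factor $z-2$, $H_5$ stays bounded as $z\uparrow2$. For $\Re z<0$,
\[
H(z)-H_5(z)\in V(z):=\operatorname{span}\{\omega^\alpha\nu_j^{z-1-|\alpha|}:\ |\alpha|\le5,\ 1\le j\le J\}.
\]
This relation can be expressed by the vanishing of an exterior product. It therefore persists for all $\Re z<2$ outside a discrete set.

Start from a subfamily of the generators that is a basis for generic $z$. Take linear combinations and divide by powers of $z-2$. We obtain a basis of $V(z)$, for $z\ne2$ near $2$, which is holomorphic and linearly independent at $z=2$. Its values at $z=2$ are combinations of $z$-derivatives of the generators. They are thus polynomials in $\omega$, $\nu_j^{-1}$, $\log\nu_j$. The limit $-I$ of $(2-z)(H-H_5)(z)$ lies in their span.
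\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
The first part of \eqref{H} follows from \eqref{ms} and \eqref{par}. The local Cauchy theory bounds the $L^3L^6$ norm of $u$ on $[t,t+c\min_j\lambda_j(t)]$, which gives the second part. Suppose that $\cE(R)=o(R^{-3})$. By Theorem~\ref{th2}, it suffices to show that $c_j\ne0$ whenever $Q^j$ has nonzero charge.

Drop the index $j$ and work in the coordinates $(t,x-\ell t)$. Let $q_t$ be the modulated profile at time $t$. Split $[T,2T]$ into intervals $I_i$ of equal length $L\sim T^{1/10}$. Pick $t_i\in I_i$ and put $\lambda_i=\lambda(t_i)$. By \eqref{in}, for $t\in3I_i$,
\[
\|u(t)-u(t_i)\|_{L^2(r_j\le\delta T/2)}\le L^{1/2}T^{-1/2+o(1)}.
\]
Pair this difference with $q_t^3$, whose $L^2$ norm is at most $T^{o(1)}$. This shows that $\int q_{t_i}q_t^3\to\int Q_\ell^4$. By uniform convexity, $\|q_t-q_{t_i}\|_4\to0$. So $u(t)-q_{t_i}\to0$ in $L^4(r_j\le\delta T/2)$, uniformly in $i$ and $t\in3I_i$.

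Let $r$ be the $|\cdot|_\ell$-distance to the center of $q_{t_i}$, and let $K$ be large and fixed. Then
\[
\int_{I_i}\int_{r\le2K\lambda_i}u^3=L\lambda_i\Big(\int Q_\ell^3+O(K^{-2})+o(1)\Big).
\]
Apply Lemma~\ref{lem:hardy} with $\sigma=1$ and a cutoff to $t\in3I_i$, $K\lambda_i\le r\le2L$. As in \eqref{L1}, we get
\[
\int_{I_i}\int_{2K\lambda_i\le r\le L}|u|^3\les L\lambda_i\big(K^{-1}+o(1)\big)+\int_{3I_i}\int_{r\le2L}\big(L|Du|^2+L^{-1}u^2\big).
\]
By \eqref{in}, the last integrals add up to at most $T^{9/10+o(1)}$. By \eqref{mom}, the same bound holds for the integral of $|F_j|$ over the regions $r\ge L$. Hence, for a nonzero bump function $\zeta\ge0$ on $(1,2)$,
\[
\int\zeta(t/T)F_j=\sum_i\zeta(t_i/T)L\lambda_i\Big(\int Q_\ell^3+O(K^{-1})+o(1)\Big)+O(T^{9/10+o(1)}).
\]
For large $K$ this is at least $T^{1-o(1)}$ in absolute value, by \eqref{par}. If $c_j$ were zero, it would be $O(T^{1/2})$ by \eqref{charge}.
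\end{proof}

\section{The interaction of the Coulomb fields}\label{alg}

We now prove Proposition~\ref{prop:alg}. There are three steps:
\begin{itemize}
\item a component of the Hessian of $I$ is a combination of arctangents with algebraic coefficients;
\item the arctangents attached to one line in velocity space are independent of the others, so their coefficients must vanish if the proposition fails;
\item the resulting equations have no real solution.
\end{itemize}
We begin with the last step, which does not involve the wave equation.

\subsection{A Hilbert form and a Hankel form}

\begin{lem}\label{lem:HH}
Let $n\ge2$, let $\mu_1,\dots,\mu_n>0$ be distinct, and let $v_1,\dots,v_n$ be nonzero real numbers. Put $w_j=\mu_j^2$ and $f(w)=\sum_j\mu_jv_j/(w_j-w)$. Then the equations
\begin{equation}\label{locus}
\sum_{i\ne j}\ \Res_{w=w_j}\ \Res_{w'=w_i}\ \frac{(f(w)-f(w'))^3\,V(w,w')}{(w-w')^2\sqrt{ww'}}=0
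\end{equation}
cannot hold for all $j$ and all $V\in\operatorname{span}\{1,\ w+w',\ ww'\}$.
\end{lem}

\begin{proof}
Suppose that they do. Fix $j$, and write
\[
e=w-w_j,\qquad e'=w'-w_j,\qquad e_i=w_i-w_j,\qquad [h]=\sum_{i\ne j}\Res_{w=w_i}\frac{h(w)}{\sqrt w}.
\]
Only the mixed terms of the cube contribute to \eqref{locus}. For $V=ee'$ we have $V/(e-e')^2=e/e'+O(e^2)$. Thus \eqref{locus} says that $[f/e]=0$, that is,
\begin{equation}\label{hilb}
\sum_{i\ne j}\frac{v_i}{w_i-w_j}=0\quad\text{for every }j .
\end{equation}
For $V=e+e'$ we have $V/(e-e')^2=1/e'+3e/e'^2+O(e^2)$. Using \eqref{hilb}, we get
\[
3\mu_jv_j[f/e^2]+[f^2/e]=0 .
\]
Write $f=-\mu_jv_j/e+f_j$. Then $[f^2/e]=[f_j^2/e]-2\mu_jv_j[f/e^2]$, and therefore
\begin{equation}\label{second}
[f_j^2/e]=\mu_jv_j\sum_{i\ne j}\frac{v_i}{e_i^2}.
\end{equation}

Square \eqref{hilb} and use $\frac1{e_ie_l}=\frac1{e_l-e_i}(\frac1{e_i}-\frac1{e_l})$. Then apply \eqref{hilb} at each index $i\ne j$. This gives the identity of Montgomery and Vaughan \cite{MV} (see also \cite{PL}),
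\[
\sum_{i\ne j}\frac{v_i^2}{e_i^2}+2v_j\sum_{i\ne j}\frac{v_i}{e_i^2}=0 .
\]
So the right-hand side of \eqref{second} is strictly negative.

For the left-hand side, put $d_i=v_i/(\mu_i+\mu_j)$ for $i\ne j$. By \eqref{hilb}, $f_j(w_j)=\sum d_i$. The divided difference of $w^{-1/2}$ at $w_i,w_l,w_j$ is
\[
\frac{\mu_i+\mu_l+\mu_j}{\mu_i\mu_l\mu_j(\mu_i+\mu_l)(\mu_i+\mu_j)(\mu_l+\mu_j)}.
\]
Hence the sum of all residues of $f_j^2/(e\sqrt w)$ on $(0,\infty)$ equals
\[
\sum_{i,l\ne j}d_id_l\Big(\frac1{\mu_j}+\frac1{\mu_i+\mu_l}\Big).
\]
The residue at $w_j$ is $\mu_j^{-1}(\sum d_i)^2$. Subtracting it, we find
\[
[f_j^2/e]=\sum_{i,l\ne j}\frac{d_id_l}{\mu_i+\mu_l}=\int_0^\infty\Big(\sum_{i\ne j}d_i\exp(-\mu_it)\Big)^2dt\ge0,
\]
a contradiction.
\end{proof}

\subsection{The Hessian of the radiation pattern}

We use the Minkowski product $\la X,X'\ra=tt'-x\cdot x'$. Let
\[
p_j=\gamma_j(1,\ell_j),\qquad \gamma_{ij}=\la p_i,p_j\ra,\qquad h_j=\la k,p_j\ra^{-1}.
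\]
Then $r_j^2=\la p_j,X\ra^2-\la X,X\ra$. Let $\beta_j$ be the orthogonal projection of $h_j\gamma_j\ell_j$ onto $\omega^\perp\subset\R^4$. Since $h_ip_i-h_jp_j$ is orthogonal to $k$,
\begin{equation}\label{dist}
|\beta_i-\beta_j|^2=2\gamma_{ij}h_ih_j-h_i^2-h_j^2 .
\end{equation}

By homogeneity, $I=\int_{\Sp^4}G(\Theta)\la k,\Theta\ra_+\,d\Theta$. Differentiating twice in $\omega$ produces an integral over the hyperplane $\la k,X\ra=0$, on which $G=\varphi^3$. For a unit vector $e\in\omega^\perp$, put $Y(y)=3(e\cdot y)^2-1$. We obtain
\[
S:=3\nabla^2I(e,e)-\Delta_{\Sp^3}I=c\fint_{\Sp^2}Y(y)\int_\R\varphi^3\big(\tau k+(0,y)\big)\,d\tau\,dy,
\]
where $\Sp^2$ is the unit sphere of $\omega^\perp$ and $c>0$. At these points
\[
\varphi=\sum_jc_jh_j\operatorname{Im}\frac1{\tau-\beta_j\cdot y-\ii h_j}.
\]
Computing the $\tau$-integral by residues gives
\begin{equation}\label{S}
\begin{gathered}
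S=\frac{3\pi c}2\sum_{i,j,l}c_ic_jc_l\,h_ih_jh_l\fint_{\Sp^2}\frac{Y}{L_{ij}L_{il}}\,dy,\\
L_{ij}=h_i+h_j-\ii(\beta_i-\beta_j)\cdot y .
\end{gathered}
\end{equation}
For $Z=(B,H)\in\R^3\times(0,\infty)$ and $L=H-\ii B\cdot y$, we have $\fint L^{-2}=|Z|^{-2}$. Integrating this along the segment from $Z$ to $Z'$ gives the second of the formulas
\begin{equation}\label{avg}
\fint\frac1L=\frac1{|B|}\arctan\frac{|B|}H,\qquad \fint\frac1{LL'}=\frac{\angle(Z,Z')}{|Z\wedge Z'|}.
\end{equation}

From now on we omit from \eqref{S} the indices with $c_j=0$, and assume that $c_1c_2\ne0$. Let $\Pi$ be the plane spanned by $p_1,p_2$, and let $\Lambda=\{j:p_j\in\Pi,\ c_j\ne0\}$. Choose future null vectors $n_\pm\in\Pi$ with $\la n_+,n_-\ra=2$. For $j\in\Lambda$ we have $p_j=\frac12(\mu_jn_++\mu_j^{-1}n_-)$, with distinct $\mu_j>0$. Put
\[
\kappa=\sqrt{\la k,n_+\ra\la k,n_-\ra},\qquad s=\sqrt{\frac{\la k,n_-\ra}{\la k,n_+\ra}},\qquad x_j=\frac{\mu_j}s,\qquad a_j=\arctan x_j .
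\]
For $j\in\Lambda$,
\[
h_jp_j=\sin^2a_j\,\frac{n_+}{\la k,n_+\ra}+\cos^2a_j\,\frac{n_-}{\la k,n_-\ra}.
\]
It follows that
\begin{equation}\label{circle}
h_j=\kappa^{-1}\sin2a_j,\qquad \beta_j=\beta_0+\kappa^{-1}\cos(2a_j)\,e,
\end{equation}
for some $\beta_0$ and a unit vector $e$ parallel to $\beta_1-\beta_2$. We use this $e$ in the definition of $S$. Note that $e\otimes e$ is rational in $\omega$. Let $S_\Lambda$ be the part of \eqref{S} with $i,j,l\in\Lambda$.

\subsection{Reduction to one line}

Let $\K$ be the field of complex rational functions on $\Sp^3$. Let $\Lf$ be its extension by $\kappa$ and by the square roots $|B|$, $|Z\wedge Z'|$ arising from \eqref{S} and \eqref{avg}. We view these as functions on a small generic open set. We call $\vartheta$ an \emph{angle of class} $D\in\K^*$ if $\tan\vartheta\in\sqrt D\,\K$. Classes are taken modulo squares. Each $a_j$ is an angle of class $\kappa^2$.

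\begin{lem}\label{lem:class}
The class of $\kappa^2$ is nontrivial. Moreover, $S-S_\Lambda$ is a linear combination over $\Lf$ of $1$ and of angles whose classes differ from that of $\kappa^2$.
\end{lem}

\begin{proof}
Consider a term of \eqref{S} that is not in $S_\Lambda$, and write $L=L_{ij}$, $L'=L_{il}$.

Suppose first that $p_i,p_j,p_l$ lie in a plane $U\ne\Pi$. If $i=j=l$, the term vanishes. Otherwise, average $Y$ over rotations about the common direction of $B$ and $B'$, and use partial fractions. This leaves only $1$ and the arctangents in \eqref{avg} belonging to pairs in $U$.

Suppose next that $p_i,p_j,p_l$ are linearly independent. Then so are $B$ and $B'$, for generic $\omega$. Average $Y$ over the reflection in their plane. It becomes a quadratic polynomial in $L,L'$, so the term is a combination of $1$, $\fint1/L$, $\fint1/L'$ and $\fint1/(LL')$. If $i,j\in\Lambda$, then $Y$ is a polynomial in $L$ alone by \eqref{circle}, and $\fint1/L$ does not occur. The same holds for $L'$ if $i,l\in\Lambda$.

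Only two kinds of angles remain: the arctangents of pairs spanning a plane $U\ne\Pi$, and the angles $\angle(Z,Z')$ of triples spanning a three-dimensional space $U$. In both cases the class is represented by a nondegenerate quadratic form $q$ in the variables $\la k,p\ra$, with $p$ running over a basis of $U$. For pairs this is \eqref{dist}. For triples it follows from Heron's formula, since \eqref{dist} gives
\[
|Z|^2=2h_ih_j(\gamma_{ij}+1),\quad |Z'|^2=2h_ih_l(\gamma_{il}+1),\quad |Z-Z'|^2=2h_jh_l(\gamma_{jl}-1).
\]

The ring $\mathbb C[k_0,\dots,k_4]/(\la k,k\ra)$ is factorial, by the Klein--Nagata theorem. In this ring $\kappa^2$ is a product of two non-associate primes, so it is not a square. If $q\kappa^2$ were a square, we would have $q=c\kappa^2+c'\la k,k\ra$ as quadratic forms on $\mathbb C^5$. If $c'=0$, then $U=\Pi$, which is false. If $c'\ne0$, then $\R^{1+4}$ is the orthogonal sum of $U$ and $\Pi$. This is impossible, as both contain timelike vectors.
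\end{proof}

We also need a classical fact. If $f_1,\dots,f_N\in\Lf^*$ are multiplicatively independent modulo constants, then $\log f_1,\dots,\log f_N$ are algebraically independent over $\Lf$. This follows from \cite[Theorem~3]{Ax}, after enlarging the family so that it contains a transcendence basis.

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
We first compute $S_\Lambda$. By \eqref{circle}, with $v=e\cdot y$,
\[
L_{ij}=2\kappa^{-1}\sin(a_i+a_j)\big(\cos(a_i-a_j)+\ii v\sin(a_i-a_j)\big).
\]
For $|a|,|a'|<\pi/2$, partial fractions give
\[
\frac12\int_{-1}^1\frac{(3v^2-1)\,dv}{(\cos a+\ii v\sin a)(\cos a'+\ii v\sin a')}=\frac{g(a)-g(a')}{\sin(a-a')},
\]
where $g(a)=3\cot a-(1+3\cot^2a)a$. The function $g$ is odd and is $O(a^3)$ at $0$. Put $m_j=c_jx_j$. Up to the factor $3\pi c/\kappa$, $S_\Lambda$ equals
\[
\Sigma=\sum_{i,j,l\in\Lambda}\frac{m_im_jm_l}{(x_i+x_j)(x_i+x_l)}\cdot\frac{g(a_i-a_j)-g(a_i-a_l)}{x_l-x_j},
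\]
where the last quotient is understood as a limit when $l=j$.

Define
\begin{gather*}
\Phi(x,x')=\frac{g(\arctan x-\arctan x')}{(x+x')^2},\qquad f(x)=\sum_{l\in\Lambda}\Big(\frac{m_l}{x_l-x}+\frac{m_l}{x_l+x}\Big),\\
\tau_j'=\sum_{l\ne j}\frac{m_l}{x_l-x_j},\qquad \tau_j''=\sum_l\frac{m_l}{x_l+x_j}.
\end{gather*}
Use the symmetry of $\Sigma$ in $j,l$, and the identity
\[
\frac1{(x_i+x_l)(x_l-x_j)}=\frac1{x_i+x_j}\Big(\frac1{x_l-x_j}-\frac1{x_l+x_i}\Big).
\]
We find
\[
\Sigma=\sum_{i,j}m_im_j\big(2(\tau_j'-\tau_i'')\Phi-m_j\p_{x'}\Phi\big)(x_i,x_j).
\]
As $\Phi$ is antisymmetric, $-\tau_i''$ can be replaced by $\tau_j''$. Since $f=-m_j/(x-x_j)+\tau_j'+\tau_j''+O(x-x_j)$, this means that
\[
\Sigma=\sum_{i,j}\ \Res_{x=x_i}\ \Res_{x'=x_j}\ f(x)f(x')^2\,\Phi(x,x').
\]
The terms with $i=j$ vanish. Off the diagonal, $\Phi$ is a rational function minus $(\arctan x-\arctan x')\,q(x,x')$, where
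\[
q(x,x')=\frac{3+x^2+x'^2+4xx'+3x^2x'^2}{(x^2-x'^2)^2}.
\]
Therefore $\Sigma\in\sum_jA_ja_j+\Lf$, with coefficients
\[
A_j=-\frac13\sum_{i\ne j}\ \Res_{x=x_j}\ \Res_{x'=x_i}\ (f(x)-f(x'))^3q(x,x')\in\Lf .
\]

Now suppose that $I$ is a polynomial in $\omega$, $\nu_j^{-1}$, $\log\nu_j$. Then $S$ is a polynomial in the $\log\nu_j$ with coefficients in $\K$. The Galois group of $\Lf/\K$ acts on $(\Lf^*/\mathbb C^*)\otimes\mathbb Q$. If $\vartheta$ is an angle of class $D$, then $\exp(2\ii\vartheta)$ is inverted by the automorphisms that change the sign of $\sqrt D$, and is fixed by the others. The $\nu_j$ are fixed by all automorphisms.

By Lemma~\ref{lem:class}, the elements $\exp(2\ii a_j)$ thus lie in a different eigenspace from the $\nu_j$ and from the exponentials of the angles in $S-S_\Lambda$. They are also multiplicatively independent modulo constants, because their zeros and poles $s=\pm\ii\mu_j$ are distinct. By the algebraic independence of logarithms, $A_j\equiv0$ for every $j\in\Lambda$.

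Substitute $x=\sqrt w/s$ and $x'=\sqrt{w'}/s$. Then $f$ becomes the function of Lemma~\ref{lem:HH}, with $v_j=2c_j\mu_j$, and
\[
q\,dx\,dx'=\frac{3s^2+(w+w'+4\sqrt{ww'})+3s^{-2}ww'}{4(w-w')^2\sqrt{ww'}}\,dw\,dw'.
\]
The term $4\sqrt{ww'}$ contributes nothing to $A_j$. Indeed, $(f(w)-f(w'))^3/(w-w')^2$ is rational in $w'$, regular at $w'=w$, and $O(w'^{-2})$ at infinity. So its residues at all the $w_i$ add up to zero. Its iterated residue at $(w_j,w_j)$ vanishes by antisymmetry.

Since $s$ is not constant, the coefficients of $s^2$, $1$ and $s^{-2}$ in $A_j$ vanish separately. These are the equations \eqref{locus} for the indices in $\Lambda$, of which there are at least two. This contradicts Lemma~\ref{lem:HH}.
\end{proof}

\end{document}
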